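\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumerate}

\title{The logarithm of the critical length in three-neighbour bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\lng}{\operatorname{long}}

\begin{document}
\maketitle

\begin{abstract}
Let $L_c(p)$ be the least $n$ for which three-neighbour bootstrap percolation with initial density $p$ fills $[n]^d$ with probability at least $1/2$. Let $W(p)$ be the corresponding length for filling a single layer that rests on an infected half-space. The known sharp threshold theorems determine $\log\log L_c(p)$ to first order. We remove one logarithm: for every $d\geq 3$, as $p\to0$,
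\[
\frac{\log L_c(p)}{W(p)}\longrightarrow
\frac{\Gamma\big(\frac{d}{d-1}\big)\,\zeta\big(\frac{d}{d-1}\big)}{(\log 2)^{1/(d-1)}}.
\]
The same limit is attained by one box growing layer by layer. For the three-neighbour rule, this settles the locality problem of Hartarsky and Teixeira to first order in $\log L_c$.

We also find the exponential rate of the probability that a cube of side proportional to $W(p)$ is filled. The main step is to show that the rare configurations which start different layers seldom occur together.
\end{abstract}

\section{Introduction}
This paper concerns the size that a cube must have before a sparse random set is likely to fill it under the three-neighbour rule. We show that the logarithm of this size is asymptotic to an explicit multiple of the critical length of a single layer.

\subsection{Definitions}
Fix $d\geq3$ and put $D=d-1$. A \emph{direction} is one of the vectors $\pm e_i$, and two sites of $\Z^d$ are neighbours if they differ by a direction. Distances and diameters are taken in the $\ell^\infty$ norm. A \emph{box} is a product of integer intervals, and its \emph{sides} are the cardinalities of these intervals. We write $\lng(R)$ for the longest side of a box $R$, and $[n]=\{1,\dots,n\}$.

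Start with a set $X$ of infected sites, and repeatedly infect any site having at least three infected neighbours. The set of sites eventually infected is denoted by $\cl{X}$. We write $\cl{X}_2$ for the same set when two neighbours suffice.

Let $A$ contain each site of $\Z^d$ independently with probability $p$. We say that $A$ \emph{fills} $[n]^d$ if $\cl{A\cap[n]^d}=[n]^d$. Let $I(n)$ be the probability of this event. The \emph{critical length} is
\[L_c=L_c(p)=\min\{n: I(n)\geq 1/2\}.\]

A \emph{wall} with direction $u$ is a half-space $H=\{x:x\cdot u\leq a\}$ with $a\in\Z$. Its \emph{$j$th layer} is $\{x:x\cdot u=a+j\}$. Put $\cl{X}_H=\cl{X\cup H}\setminus H$ and $H_a=\{x:x_d\leq a\}$. The \emph{critical length of a layer} is
\[
W=W(p)=\min\{n:J(n)\geq1/2\},\quad\text{where}\quad
J(n)=\Prb\big([n]^D\times\{1\}\subseteq\cl{A\cap[n]^d}_{H_0}\big).
\]

All asymptotic statements refer to $p\to0$, and \emph{whp} means with probability $1-o(1)$. We write $\omega(t)$ for a quantity whose ratio to $t$ tends to $+\infty$. The following scales are used throughout:
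\[
q=-\log(1-p),\quad s=q^{-1/(d-2)},\quad y=\lceil\log^2(1/p)\rceil,\quad
\ell=\lceil p^{-3}\rceil,\quad b=\ell^2,\quad m=\ell^3 .
\]
Note that $s\leq 1/p$, and that every fixed power of $y$ is $o(s)$.

\subsection{Previous work on the critical length}
Bootstrap percolation was introduced by Chalupa, Leath and Reich~\cite{CLR}. For the two-neighbour rule, Aizenman and Lebowitz~\cite{AL} found the order of $\log L_c$, and Holroyd~\cite{Hol} proved that $\log L_c\sim\pi^2/(18p)$ in the plane. The second term in the plane was then studied in~\cite{GHM,HM,HT}.

With three neighbours the critical length is doubly exponential in $s$. The upper bound goes back to Schonmann~\cite{Sch}. The lower bound is due to Cerf and Cirillo~\cite{CC} for $d=3$ and to Cerf and Manzo~\cite{CM} in general. Put
\[
\beta(v)=\frac{2v-v^2+\sqrt{4v-4v^2+v^4}}{2},\qquad
g(z)=-\log\beta(1-e^{-z}),\qquad
\lambda=\int_0^\infty g(t^{d-2})\,dt<\infty .
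\]
Balogh, Bollob\'as and Morris~\cite{BBM} for $d=3$, and the same authors with Duminil-Copin~\cite{BBDM} for all $d$, established the sharp threshold
\begin{equation}\label{known}
\log\log L_c=(\lambda+o(1))s .
\end{equation}
Uzzell~\cite{Uzz} lowered the upper bound to $\lambda s-c\sqrt s$ for some $c>0$.

These results leave $\log L_c$ undetermined by a factor $e^{o(s)}$. Part of the loss is built into the method. The upper bound in~\cite{BBM} compares a face of a growing box with a structure of thickness two, the lower bound uses thick slabs instead, and the two structures are only shown to agree on the logarithmic scale.

Hartarsky and Teixeira~\cite{HT} proved that the planar two-neighbour model is \emph{local}: it is very accurately described by a model in which only one patch of infection grows. Among their open problems they raised the question of locality in higher dimensions, and eventually for the $r$-neighbour rule. For $r=3$, the proof of~\eqref{known} shows only that a single growing patch gives the correct first-order value of $\log\log L_c$.

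\subsection{Results of the paper}
We use the following notion of local growth.

\begin{definition}
The set $A$ fills $[n]^d$ \emph{by layers} if there are boxes $R_0\subset R_1\subset\dots\subset R_t=[n]^d$ with the following properties. The box $R_0$ is a cube of side $m$ contained in $A$. Each $R_{i+1}$ is obtained by adding one layer to a face of $R_i$. Finally $R_{i+1}\subseteq\cl{R_i\cup A_i}$, where $A_i$ is the set of sites of $A\cap[n]^d$ within distance $m$ of $R_i$.
\end{definition}

Set
\[
\kappa_d=\frac{\Gamma(d/D)\,\zeta(d/D)}{(\log2)^{1/D}},\qquad\text{so that}\qquad
\kappa_3=\frac{\zeta(3/2)}{2}\sqrt{\frac{\pi}{\log 2}}=2.78\ldots
\]

\begin{theorem}\label{main}
Fix $d\geq3$ and $\varepsilon>0$. The following hold uniformly in $n$.
\begin{enumerate}[(i)]
\item If $\log n\leq(1-\varepsilon)\kappa_dW$, then whp $A$ does not fill $[n]^d$.
\item If $\log n\geq(1+\varepsilon)\kappa_dW$, then whp $A$ fills $[n]^d$ by layers.
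\end{enumerate}
In particular,
\[\log L_c(p)=(\kappa_d+o(1))\,W(p).\]
\end{theorem}

We also determine the cost of filling a cube of critical size.

\begin{theorem}\label{profile}
For every fixed $d\geq 3$ and $x>0$,
\[
\log I(\lfloor xW\rfloor)=(d+o(1))\,W\int_0^x\log\big(1-2^{-t^{d-1}}\big)\,dt .
\]
\end{theorem}

\begin{remark}
Our proof gives $\log W=(\lambda+o(1))s$, and so it contains a proof of~\eqref{known}. Theorem~\ref{main} says further that $\log\log L_c=\log W+\log\kappa_d+o(1)$. Thus all divergent corrections to~\eqref{known}, and the constant term as well, are determined by a single layer. We do not compute these corrections. Nor do we obtain an error term comparable to the one in the planar locality theorem of~\cite{HT}, or treat rules with more than three neighbours.
\end{remark}

\subsection{Structure of the paper}
A new layer on an infected face is started by a rare local configuration, which we call a nucleus. Nuclei for consecutive layers are positively correlated, because sites of the second layer help the first layer to grow. If one cluster of sites typically started several layers, the constant in Theorem~\ref{main} would be different.

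Section~2 proves a local result, Theorem~\ref{local}, which excludes this: two nuclei close together are exponentially less likely than one. Pair estimates of this form are the usual route to Poisson approximation~\cite{AGG}; Falgas-Ravry~\cite{FR} proved one for the small components of nearest neighbour graphs. We obtain ours by resampling the first layer.

In Section~3 we deduce a global result, Theorem~\ref{global}, which bounds the probability of any growth up to scale $W$. Section~4 supplies the matching constructions and proves Theorems~\ref{main} and~\ref{profile}. We use the inequalities of Harris~\cite{Har} and of van den Berg and Kesten~\cite{BK} (BK) in their standard forms for increasing events.

\section{Proof of the local theorem}
Call a box \emph{small} if its diameter is at most $m$. For a box $\Lambda$ and a wall $H$, let $E(\Lambda,H)$ be the event that $\cl{A\cap\Lambda}_H$ has a connected component of diameter at least $\ell$. A site outside $\Lambda\cup H$ has at most two neighbours in $\Lambda\cup H$, so $\cl{A\cap\Lambda}_H\subseteq\Lambda$.

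\begin{theorem}\label{local}
There is a constant $c=c(d)>0$ such that, uniformly over small boxes $\Lambda$ and distinct walls $H,H'$ with the same direction,
\[
\Prb(E(\Lambda,H))\leq e^{-(D\lambda-o(1))s}
\qquad\text{and}\qquad
\Prb\big(E(\Lambda,H)\cap E(\Lambda,H')\big)\leq e^{-(D\lambda+c)s}
\]
for all sufficiently small $p$.
\end{theorem}

We first set up two tools, both of which will be used again in Section~3.

\subsection{Spots and droplets}
A box $R$ is \emph{spanned} by $X$ if $\cl{X\cap R}_2=R$. The following facts about the two-neighbour rule are standard and hold in every dimension (see~\cite{AL,Hol}).
\begin{itemize}
\item For finite $X$, the components of $\cl{X}_2$ are boxes spanned by $X$.
\item If $R$ is spanned by $X$ and $\lng(R)\geq k\geq1$, then $R$ contains a box $R'$ spanned by $X$ with $k\leq\lng(R')\leq2k$.
\item If $R$ is spanned by $X$, then $|X\cap R|\geq(\lng(R)+1)/2$.
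\end{itemize}
By the last fact, a box $R$ with $\lng(R)=j$ satisfies
\begin{equation}\label{span}
\Prb(R\text{ is spanned by }A)\leq(j^dp)^{\lceil(j+1)/2\rceil}.
\end{equation}

\begin{definition}
A \emph{spot} is a box $R$ spanned by $A$ with $y\leq\lng(R)\leq2y$.

Let $H$ be a wall or the empty set. An \emph{$(X,H)$-droplet} is a finite connected set $K$, disjoint from $H$, whose sites can be ordered so that each one either belongs to $X$ or has three neighbours among $H$ and the earlier sites of $K$. It is \emph{attached} if it meets the first layer of $H$. Otherwise it is an $(X,\emptyset)$-droplet, and we call it \emph{free}. When $X$ is not mentioned, $X=A$.
\end{definition}

For finite $X$, the components of $\cl{X}_H$ are $(X,H)$-droplets. We often use the following observation, which is the Aizenman--Lebowitz argument in the form used in~\cite{CC}. For an integer $a\geq1$,
\begin{equation}\label{sub}
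\text{a droplet of diameter at least $a$ contains a droplet with diameter in $[a,2a]$.}
\end{equation}
Indeed, add the sites in order. At each stage the components are droplets, and one step raises their largest diameter from $t$ to at most $2t+2$.

For a box $\Lambda$ and a direction $u$, let $\nu_u(\Lambda)$ be the number of walls with direction $u$ for which $\Lambda$ contains an attached droplet of diameter at least $\ell$.

\begin{lemma}\label{crude}
Let $\Lambda$ be a small box, let $k\geq1$ and $a\geq\ell$ be integers, and let $p$ be sufficiently small.
\begin{enumerate}[(i)]
\item The probability that $\Lambda$ contains $k$ disjoint spots is at most $p^{ky/3}$.
\item The probability that $\Lambda$ contains a free droplet of diameter at least $a$ is at most $p^{a/4}$. The same holds for an $(A,H_0)$-droplet whose projection on the $d$th axis has diameter at least $a$.
\item $\Prb(\nu_u(\Lambda)\geq k)\leq p^{k/3}$.
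\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{span}, the expected number of spots in $\Lambda$ is at most $(m+1)^{2d}((2y)^dp)^{y/2}\leq p^{y/3}$. Disjoint boxes are spanned independently, so (i) follows.

For the rest we use the comparison with slabs from~\cite{CC}. Let $K\subseteq\Lambda$ be an $(A,H)$-droplet. Let $\Pi$ be a union of $y$ consecutive hyperplanes normal to an axis, these being layers of $H$ if $H\neq\emptyset$. A site of $\Pi$ has at most one neighbour outside $\Pi$, so $K\cap\Pi\subseteq\cl{A\cap K\cap\Pi}_2$. Hence, if $K\cap\Pi$ has a component of diameter at least $y-1$, then $\Lambda\cap\Pi$ contains a spot.

A droplet as in (ii) crosses $\lfloor a/y\rfloor$ disjoint slabs of this kind. For a wall counted by $\nu_u(\Lambda)$, the droplet either lies in the first $y$ layers or crosses them, so these layers contain a spot. Among $k$ such walls there are $\lceil k/y\rceil$ whose first $y$ layers are disjoint. Parts (ii) and (iii) now follow from (i).
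\end{proof}

\subsection{Tracks}
We record the growth of a family of boxes by a sequence of slabs. This record takes the place of Holroyd's hierarchies~\cite{Hol}. We work in $\Z^{d'}$ with $d'\geq2$, and fix an integer $h\geq1$.

For a box $Q$, a direction $u$ and $j\in[h]$, let $C_j(Q,u)$ be the translate by $ju$ of the face of $Q$ in direction $u$. Let $C_j^+(Q,u)$ consist of the sites of the same hyperplane within distance $2h$ of $C_j(Q,u)$. Given a sequence $(Q_k,u_k)_{k\leq N}$, we write
\[
C_{k,j}=C_j(Q_k,u_k),\quad C^+_{k,j}=C^+_j(Q_k,u_k),\quad
\Sigma_k=\bigcup_{j\leq h}C_{k,j},\quad \Sigma^+_k=\bigcup_{j\leq h}C^+_{k,j},
\]
and we let $n_i(k)$ be the number of $k'<k$ with $u_{k'}=\pm e_i$.

\begin{definition}
The sequence is a \emph{track} of length $N$ and \emph{allowance} $a$ if:
\begin{itemize}
\item[(T1)] the slabs $\Sigma_k$ are pairwise disjoint;
\item[(T2)] whenever $k\neq k'$, $u_k=u_{k'}$, and $C^+_{k,j}$ and $C^+_{k',j'}$ lie in the same hyperplane, these two sets are at distance greater than $5h$;
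\item[(T3)] the $i$th side of $Q_k$ is at most $a+hn_i(k)$, for all $i$ and $k$.
\end{itemize}
\end{definition}

\begin{lemma}\label{process}
Suppose we are given at most $a/(11h)$ boxes with sides at most $h$, called \emph{seeds}, and that some pairs $(Q,u)$ are declared \emph{open}. For every $N$, at least one of the following holds.
\begin{enumerate}[(i)]
\item There is a track of length $N$ and allowance $a$ in which every pair is open and every box contains a seed.
\item The seeds are covered by a family $\mathcal Q$ of boxes at pairwise distance greater than $10h$, each with sum of sides at most $d'a+Nh$, such that no pair $(Q,u)$ with $Q\in\mathcal Q$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the seeds. If two boxes are within distance $10h$, replace them by the smallest box containing both. Otherwise, if $(Q,u)$ is open for some current box $Q$, record $(Q,u)$ and extend $Q$ by $h$ layers in direction $u$. Stop when $N$ pairs have been recorded or no move is possible.

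Consider the sum, over the current boxes, of the $i$th side plus $10h$. It is at most $a$ initially, and it does not increase in a merger. It grows by $h$ in an extension along the $i$th axis, and is unchanged by other extensions. This proves (T3) and the bound on the sides in (ii).

At the $k$th extension, $\Sigma_k$ is disjoint from all current boxes, while each earlier slab lies in one of them. This gives (T1). If (T2) failed with $k'<k$, then $\Sigma_{k'}$ would be within distance $2h+5h+2h$ of $Q_k$, and hence contained in $Q_k$. This is impossible, because the hyperplane of $C_{k,j}$ meets $\Sigma_{k'}$ and misses $Q_k$.
\end{proof}

For a track with allowance $\eta\sigma$, where $\eta,\sigma>0$, put
\[z_k=\prod_{i:\,u_k\neq\pm e_i}\Big(\eta+\frac{hn_i(k)}{\sigma}\Big).\]
Then $z_k\geq\eta^{d'-1}$, and (T3) gives $|C_{k,j}|\leq z_k\sigma^{d'-1}$. The next lemma is a form of the variational principle of~\cite{Hol,BBDM}.

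\begin{lemma}\label{var}
Let $\varphi:(0,\infty)\to[0,\infty)$ be convex and tend to $0$ at infinity. Put $x=\eta+Nh/(d'\sigma)$. Then
\[h\sum_{k=1}^N\varphi(z_k)\geq d'\sigma\int_\eta^x\varphi(t^{d'-1})\,dt .\]
\end{lemma}

\begin{proof}
We have $\varphi(z)=\int(\alpha-z)_+\,\varphi''(d\alpha)$, where $\varphi''$ is a nonnegative measure. So we may take $\varphi(z)=(\alpha-z)_+$. Put $\xi=\min(x,\alpha^{1/(d'-1)})$. We may assume $\xi>\eta$, since otherwise the right-hand side vanishes.

Follow the path from $(\eta,\dots,\eta)$ whose $k$th step increases the coordinate parallel to $u_k$ by $h/\sigma$. During this step the product of the coordinates grows at rate $z_k$. Stop when the coordinates sum to $d'\xi$; their product is then at most $\xi^{d'}$. Using $\varphi(z_k)\geq\alpha-z_k$ up to this point and $\varphi\geq0$ afterwards, we get
\[
\frac h\sigma\sum_k\varphi(z_k)\geq\alpha d'(\xi-\eta)-(\xi^{d'}-\eta^{d'})
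=d'\int_\eta^x(\alpha-t^{d'-1})_+\,dt.\qedhere
\]
\end{proof}

\subsection{Resampling the first layer}
The function $\beta$ is increasing on $[0,1]$ by~\cite[Proposition~3]{BBM}. It is also concave. Indeed, with $\psi=4v-4v^2+v^4\geq v^4$ we have
\[2\beta''\leq-2+\frac{6v^2-4}{\sqrt\psi}\leq0.\]
Thus $g$ is convex and decreases to $0$.

\begin{lemma}\label{gaps}
There is a constant $z_*\in(0,1)$ for which the following holds with $\tilde g(z)=g(z)+(z_*-z)_+$. Let $U_j,U_j',V_j$ $(j\geq1)$ be independent events with a common probability $v\leq1-e^{-z}$, and let $\mathcal J$ be a finite set of indices. Then
\begin{align*}
\Prb\Big(\bigcap_{j\in\mathcal J}(V_j\cup U_j\cup U_{j+1})\Big)&\leq e^{-g(z)|\mathcal J|},\\
\Prb\Big(\bigcap_{j\in\mathcal J}(V_j\cup U_j\cup U_{j+1})\cap(V_j\cup U'_j\cup U'_{j+1})\Big)&\leq e^{-\tilde g(z)|\mathcal J|}.
\end{align*}
\end{lemma}

\begin{proof}
By monotonicity we may take $v=1-e^{-z}$. Distinct maximal intervals of $\mathcal J$ involve distinct events, so we may also take $\mathcal J=[n]$. The first probability is then at most $\beta(v)^n$; this is the $L$-gap estimate of~\cite[Lemma~6]{BBM}.

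If the second event holds and exactly $t$ of $V_1,\dots,V_n$ occur, then at least $(n-t)/2$ of $U_1,\dots,U_{n+1}$ occur, and likewise for the $U_j'$. So at least $n$ of these $3n+2$ events occur, which has probability at most $(32v)^n$. Since $\beta(v)\geq\sqrt{v(1-v)}$, we can choose $z_*$ so that $32v\leq\beta(v)/e$ for $z\leq z_*$. For $z>z_*$ the second bound follows from the first.
\end{proof}

The function $\tilde g$ is convex, and $\tilde\lambda:=\int_0^\infty\tilde g(t^{D-1})\,dt$ is strictly larger than $\lambda$.

\begin{proof}[Proof of Theorem~\ref{local}]
By symmetry we may assume that $H=H_0$, $H'\supseteq H_1$ and $\Lambda\cap H_0=\emptyset$. Fix $\varepsilon>0$. Choose $0<\eta<B$ so that $D\int_\eta^B g(t^{D-1})\,dt\geq D\lambda-\varepsilon$, and likewise for $\tilde g$ and $\tilde\lambda$. We use tracks in $\Z^D$ with
\[h=6y,\qquad\sigma=s,\qquad\text{allowance }\eta s,\qquad N=\lceil DBs/h\rceil .\]

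Let $\mathcal B$ be the event that $\Lambda$ contains either more than $\eta s/(11h)$ disjoint spots, or an $(A,H_0)$-droplet whose projection on the $d$th axis has diameter at least $\ell$. By Lemma~\ref{crude}, $\Prb(\mathcal B)=e^{-\omega(s)}$.

Take a maximal family of disjoint spots in $\Lambda$. Enlarge each by $2y$ in every direction and project it to $\Z^D$. These projections are the seeds. Let $A^*$ be the set of sites of $A\cap\Lambda$ lying over no seed, and put $Y=\cl{A^*}_2$. Every spot in $\Lambda$ lies over a seed, and so is not spanned by $A^*$. Hence the components of $Y$ are boxes spanned by $A$ with longest side less than $y$.

For $1\leq j<h$ put
\[\Delta_j(Q,u)=\big(C_j(Q,u)\times\{1,2\}\big)\cup\big(C_{j+1}(Q,u)\times\{1\}\big),\]
and define $\Delta^+_j(Q,u)$ in the same way from the sets $C^+$. Declare $(Q,u)$ open if $Y$ meets $\Delta_j^+(Q,u)$ for every $j<h$. Call a track open if all its pairs are open.

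Let $\mathcal T$ be the set of tracks whose boxes all meet the projection of $\Lambda$. By (T3), $|\mathcal T|\leq m^{O(N)}=e^{o(s)}$.

\begin{claim}\label{c1}
On $E(\Lambda,H_0)\setminus\mathcal B$, some track in $\mathcal T$ is open.
\end{claim}
\begin{proof}
Otherwise Lemma~\ref{process}(ii) gives a family $\mathcal Q$. For $Q\in\mathcal Q$ and each direction $u$, choose $j(u)<h$ with $\Delta^+_{j(u)}(Q,u)\cap Y=\emptyset$. Let $P$ be the box obtained by moving each face of $Q$ outwards by the corresponding $j(u)-1$. Let $Z$ be the union of the pillars $P\times\{1,2,\dots\}$. These pillars are more than $8h$ apart.

The set $H_0\cup Z\cup Y$ contains $A\cap\Lambda$. A site $x$ outside it has at most one neighbour in each of $H_0$, $Z$ and $Y$. Suppose $x$ has three neighbours in the union. Then $x$ lies in the first layer, and $x-u$ lies in a pillar for some horizontal direction $u$. All neighbours of $x$ other than $x-e_d$ and $x-u$ lie in the corresponding set $\Delta^+_{j(u)}(Q,u)$. None of them is in $Y$, a contradiction.

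Therefore $\cl{A\cap\Lambda}_{H_0}\subseteq Z\cup Y$. Each component of this closure lies in $Y$ or within distance $y$ of a single pillar. Its projection to $\Z^D$ thus has diameter $O(s)$, which is less than $\ell$. As $\mathcal B$ fails, so does $E(\Lambda,H_0)$.
\end{proof}

Now fix $\tau=(Q_k,u_k)_{k\leq N}\in\mathcal T$. Call an index $(k,j)\in[N]\times[h-1]$ a \emph{gap} if $\Delta_j(Q_k,u_k)\cap A=\emptyset$. Choose a constant $\delta>0$ so small that $2\delta\tilde g(\eta^{D-1})\leq\varepsilon$ and that there are at most $e^{\varepsilon s}$ sets of at most $2\delta s$ indices. Let $F_\tau$ be the event that there are at most $\delta s$ gaps.

\begin{claim}\label{c2}
Uniformly in $\tau$, the probability that $\tau$ is open and $F_\tau$ fails is $e^{-\omega(s)}$.
\end{claim}
\begin{proof}
Let $\mathcal R$ consist of the single sites of $\bigcup_k(\Sigma^+_k\setminus\Sigma_k)\times\{1,2\}$, together with the boxes $R$ with $2\leq\lng(R)<y$ that meet $\bigcup_k\Sigma^+_k\times\{1,2\}$. If $\tau$ is open and $(k,j)$ is a gap, then $\Delta^+_j(Q_k,u_k)$ meets a component of $Y$ belonging to $\mathcal R$. By (T2), one such component $R$ serves at most $4D\lng(R)$ indices. So on the event in question there are disjoint boxes of $\mathcal R$, all spanned by $A$, whose longest sides sum to at least $\delta s/(4D)$.

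For any fixed $\theta>0$, summing over such families bounds the probability by
\[
\exp\Big(-\frac{\theta\delta s}{4D}+\sum_{R\in\mathcal R}e^{\theta\lng(R)}\,\Prb(R\text{ is spanned by }A)\Big).
\]
There are $O(Nh^2s^{D-2})=O(h/p)$ single sites in $\mathcal R$, and they contribute $O(h)$ to the sum. By~\eqref{span}, the other boxes contribute
\[O(s^D)\sum_{j=2}^{y}j^{2d}e^{\theta j}(j^dp)^{\lceil(j+1)/2\rceil}=O(s^Dp^2)=O(1).\]
The sum is therefore $o(s)$, and $\theta$ was arbitrary.
\end{proof}

Let $A'$ be obtained from $A$ by resampling the first layer of $H_0$ independently. For each $k$, we apply Lemma~\ref{gaps} with the following events: $U_j$ is the event that $A$ meets $C_{k,j}\times\{1\}$, $U'_j$ that $A'$ meets it, and $V_j$ that $A$ meets $C_{k,j}\times\{2\}$. Their common probability is $1-e^{-q|C_{k,j}|}\leq1-e^{-z_k}$. By (T1), different values of $k$ give independent families. Summing over the possible sets of gaps and using Lemma~\ref{var}, we obtain for small $p$
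\[
\Prb(F_\tau)\leq\exp\Big(2\varepsilon s-(h-1)\sum_kg(z_k)\Big)\leq e^{-(D\lambda-4\varepsilon)s}.
\]
If $F_\tau$ holds for both $A$ and $A'$, then at most $2\delta s$ indices are gaps for one or the other. In the same way,
\begin{equation}\label{double}
\Prb(F_\tau\text{ holds for both }A\text{ and }A')\leq e^{-(D\tilde\lambda-4\varepsilon)s}.
\end{equation}

By Claims~\ref{c1} and~\ref{c2}, $E(\Lambda,H_0)\subseteq\bigcup_{\tau\in\mathcal T}F_\tau$ up to an event of probability $e^{-\omega(s)}$. Since $\varepsilon$ was arbitrary, the first assertion of the theorem follows.

Let $\mathcal F$ be the $\sigma$-field generated by the sites outside the first layer. The event $E'=E(\Lambda,H')$ belongs to $\mathcal F$, and the left-hand side of~\eqref{double} equals $\E[\Prb(F_\tau\mid\mathcal F)^2]$. By Cauchy--Schwarz and the first assertion,
\[
\Prb(F_\tau\cap E')=\E\big[\Prb(F_\tau\mid\mathcal F)\mathbf 1_{E'}\big]
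\leq\exp\Big(-\Big(\frac{D(\lambda+\tilde\lambda)}{2}-2\varepsilon-o(1)\Big)s\Big).
\]
Summing over $\tau$ and taking $\varepsilon$ small gives the second assertion with $c=D(\tilde\lambda-\lambda)/4$.
\end{proof}

\section{Proof of the global theorem}
Let $\mathcal N$ be the event that $\cl{A\cap[m]^d}_{H_0}$ contains an axis-parallel segment of $\ell+1$ sites in the first layer. Define
\[\rho=\Prb(\mathcal N)/m^D,\qquad M=\rho^{-1/D}.\]
We shall see in Section~4 that $W$ is asymptotic to a constant multiple of $M$. We need the following lower bound.

\begin{lemma}[special case of Lemma~8 of~\cite{BBM}]\label{bbm}
Run bootstrap percolation on $[n+1]^D\times[2]$ from density $p$, with threshold two in the first layer and three in the second. Uniformly in $n\geq 2$, the set $[n]^D\times\{1\}$ becomes infected with probability at least $e^{-(D\lambda+o(1))s}$.
\end{lemma}

Together with Theorem~\ref{local}, this yields
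\begin{equation}\label{size}
\Prb(\mathcal N)=e^{-(D\lambda+o(1))s},\qquad \log M=(\lambda+o(1))s.
\end{equation}
In particular $M$ exceeds every fixed power of $1/p$. Put
\[f(z)=-\log(1-e^{-z})=\sum_{k\geq1}\frac{e^{-kz}}k,\qquad\Phi(x)=\int_0^xf(t^D)\,dt .\]
The function $f$ is convex, and termwise integration gives $\Phi(\infty)=\Gamma(d/D)\zeta(d/D)$.

\begin{theorem}\label{global}
Fix $x>0$. Uniformly in $n\leq M^2$, the probability that $\cl{A\cap[n]^d}$ has a component whose bounding box has sum of sides at least $dxM$ is at most
\[\exp\big(-(d\,\Phi(x)-o(1))M\big).\]
\end{theorem}

\subsection{Nuclei in a single layer}
\begin{definition}
A \emph{nucleus} for a wall $H$ is an attached $(A,H)$-droplet with diameter in $[b,2b]$.
\end{definition}

A nucleus is defined only through its diameter, so it might fail to start a new layer. Our first use of the pair estimate shows that such nuclei are negligible.

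\begin{lemma}\label{true}
The probability that $[m]^d$ contains a nucleus for $H_0$ is at most $(1+o(1))\Prb(\mathcal N)$.
\end{lemma}

\begin{proof}
Write $\Lambda=[m]^d$, $S=\cl{A\cap\Lambda}_{H_0}$ and $T=\cl{A\cap\Lambda}_{H_1}$. By Theorem~\ref{local} and~\eqref{size}, the probability that there is a nucleus and that $E(\Lambda,H_1)$ holds is $o(\Prb(\mathcal N))$. It remains to consider the event that $S$ has a component of diameter at least $b$ while both $\mathcal N$ and $E(\Lambda,H_1)$ fail.

On this event every component $K$ of $T$ has diameter less than $\ell$, and $K\subseteq\cl{A\cap K}_2$. The part of $S$ above the first layer lies in $T$. The part of $S$ in the first layer is closed under the two-neighbour rule of that layer, so its components are boxes. They have diameter less than $\ell$, because $\mathcal N$ fails. Such a box $R$ lies in the two-neighbour closure of $(A\cap R)\cup(T\cap(R+e_d))$. Writing $\Lambda(z,r)$ for the set of sites of $\Lambda$ within distance $r$ of $z$, we conclude that
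\[z\in\cl{A\cap\Lambda(z,2\ell)}_2\qquad\text{for every }z\in S.\]

If $z$ belongs to the large component, then $S\cap\Lambda(z,y)$ contains a connected set of diameter at least $y$. This set lies in $\cl{A\cap\Lambda(z,3\ell)}_2$, so $\Lambda(z,3\ell)$ contains a spot. Hence $\Lambda$ contains at least $b/(7\ell)=\ell/7$ disjoint spots. By Lemma~\ref{crude}(i) this has probability $e^{-\omega(s)}=o(\Prb(\mathcal N))$.
\end{proof}

\begin{corollary}\label{poisson}
Let $C$ be a box in the first layer of a wall $H$, with sides at most $t_1M,\dots,t_DM$. Uniformly for $t_1,\dots,t_D$ in a compact subset of $(0,\infty)$,
\[\Prb(\text{some nucleus for }H\text{ meets }C)\leq1-e^{-t_1\cdots t_D}+o(1).\]
\end{corollary}

\begin{proof}
Stand cubes of side $m$ on the wall, at spacing $m-2b$ along each axis of the layer. Every nucleus meeting $C$ lies in one of $(1+o(1))t_1\cdots t_D(M/m)^D$ such cubes. By Lemma~\ref{true}, each cube contains a nucleus with probability at most $(1+o(1))(m/M)^D$. Now apply Harris's inequality to the complementary events.
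\end{proof}

\subsection{Nuclei in many layers}
\begin{proof}[Proof of Theorem~\ref{global}]
Fix $\varepsilon>0$ and $0<\eta<x/3$. We use tracks in $\Z^d$ with
\[
h=b\big\lceil\sqrt{\log(1/p)}\big\rceil,\qquad\sigma=M,\qquad\text{allowance }\eta M,\qquad
N=\lfloor d(x-2\eta)M/h\rfloor .
\]
Let $\mathcal T$ be the set of tracks whose boxes all meet $[n]^d$. Since $\log M=o(h)$, we have $|\mathcal T|\leq M^{O(N)}=e^{o(M)}$.

Take a maximal family of disjoint free droplets in $[n]^d$ with diameters in $[b,2b]$. The seeds are their bounding boxes, enlarged by $2b$ in every direction. By Lemma~\ref{crude}(ii) and BK, the event $\mathcal B$ that there are more than $\eta M/(11h)$ seeds satisfies
\[\Prb(\mathcal B)\leq(n^dp^{b/4})^{\eta M/(11h)}=e^{-\omega(M)}.\]
Put $X=A\cap[n]^d$, let $A^*$ be the part of $X$ outside the seeds, and put $Y=\cl{A^*}$. Every free droplet in $[n]^d$ with diameter in $[b,2b]$ lies in a seed, and so contains no site of $A^*$. By~\eqref{sub}, all components of $Y$ have diameter less than $b$.

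Let $H(Q,u,j)$ be the wall with direction $u$ whose first layer contains $C_j(Q,u)$. Declare $(Q,u)$ open if, for every $j\in[h]$, some nucleus for $H(Q,u,j)$ meets $C_j^+(Q,u)$.

\begin{claim}\label{c3}
If the event in the theorem holds and $\mathcal B$ fails, then some track in $\mathcal T$ is open.
\end{claim}
\begin{proof}
Otherwise Lemma~\ref{process}(ii) gives a family $\mathcal Q$. For $Q\in\mathcal Q$ and each $u$, choose $j(u)\leq h$ such that no nucleus for $H(Q,u,j(u))$ meets $C^+_{j(u)}(Q,u)$. Let $P$ be obtained by moving each face of $Q$ outwards by the corresponding $j(u)-1$. The boxes $P$ are more than $8h$ apart. Let $Z$ be the set of sites within distance $b$ of one of them. We show that $\cl{X}\subseteq Y\cup Z$.

We have $X\subseteq Y\cup Z$. Infect further sites one at a time, and suppose that $z$ is the first one outside $Y\cup Z$. Let $S$ be the infected set just after $z$ is added. The infected neighbours of $z$ are not all in $Y$, so $z$ is at distance $b+1$ from some $P$. Thus $z$ lies in layer $b+1$ of one of the walls $H=H(Q,u,j(u))$ belonging to $P$.

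Let $K$ be the component of $z$ in $S\setminus H$; it is an $(X,H)$-droplet. Since $S\subseteq Y\cup Z\cup\{z\}$ and the components of $Y$ have diameter less than $b$, the set $K$ lies within distance $2b+1$ of $P$. As $P\subseteq H$, it follows that $K$ avoids all seeds. So $K$ is an $(A^*,H)$-droplet.

If $K$ were free we would have $z\in Y$. Hence $K$ is attached, and its diameter is at least $b$. By~\eqref{sub} it contains an $(A^*,H)$-droplet with diameter in $[b,2b]$. This droplet is too large to lie in $Y$, so it is attached too. It is therefore a nucleus for $H$, and it meets $C^+_{j(u)}(Q,u)$ because $h+2b+1\leq2h$. This contradicts the choice of $j(u)$.

Consequently every component of $\cl{X}$ lies in $Y$ or within distance $2h$ of a single $Q\in\mathcal Q$. The sides of its bounding box sum to at most $d\eta M+Nh+4dh<dxM$, and so the event in the theorem fails.
\end{proof}

Fix $\tau\in\mathcal T$, and write $H_{k,j}=H(Q_k,u_k,j)$. If $\tau$ is open, choose for each $k\leq N$ and $j\leq h-2b$ a nucleus $K_{k,j}$ for $H_{k,j}$ that meets $C^+_{k,j}$. Call $(k,j)$ \emph{exceptional} if $K_{k,j}\not\subseteq\Sigma_k$, or if $K_{k,j}$ meets $K_{k,j'}$ for some $j'\neq j$. In the first case $K_{k,j}$ meets $\Sigma_k^+\setminus\Sigma_k$, because it is connected and $j\leq h-2b$.

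\begin{claim}\label{c4}
For fixed $\delta>0$, uniformly in $\tau$, the probability that $\tau$ is open and has more than $\delta M$ exceptional indices is $e^{-\omega(M)}$.
\end{claim}
\begin{proof}
A \emph{block} is a translate of $[10b]^d$ by an element of $5b\Z^d$ that meets $\bigcup_k\Sigma_k^+$. It is \emph{marginal} if it meets some $\Sigma_k^+\setminus\Sigma_k$. There are $O(M^d)$ blocks, of which $O(hM^D)$ are marginal. For a block $U$ and a direction $u$, put $w(U,u)=\nu_u(U)$ if $U$ is marginal or $\nu_u(U)\geq2$, and $w(U,u)=0$ otherwise.

A nucleus, or the union of two intersecting nuclei, has diameter at most $4b$. So for each exceptional index $(k,j)$ there is a block $U\supseteq K_{k,j}$ such that $w(U,u_k)$ counts the wall $H_{k,j}$. By (T2), two indices cannot have both the same block and the same wall. The number of exceptional indices is thus at most $\sum_{U,u}w(U,u)$.

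At most $10b$ walls with direction $u$ have a first layer meeting $U$. By Theorem~\ref{local} and~\eqref{size},
\[
\Prb(\nu_u(U)\geq1)\leq M^{-D}e^{o(s)},\qquad
\Prb(\nu_u(U)\geq2)\leq M^{-D}e^{-cs+o(s)}.
\]
Hence $\sum_{U,u}\Prb(w(U,u)>0)\leq Me^{-c's}$ for some constant $c'>0$.

Fix $\theta>0$ and put $i_0=s/\sqrt{\log(1/p)}$. By Lemma~\ref{crude}(iii), each $w=w(U,u)$ satisfies
\[
\E e^{\theta w}-1\leq e^{\theta i_0}\Prb(w>0)+\sum_{i>i_0}e^{\theta i}p^{i/3}
=e^{o(s)}\Prb(w>0)+e^{-\omega(s)}.
\]
It follows that $\sum_{U,u}(\E e^{\theta w(U,u)}-1)=o(M)$. The pairs $(U,u)$ split into $r=2d\cdot2^d$ classes, within each of which the blocks are disjoint and the variables $w(U,u)$ are independent. Markov's inequality in each class gives
\[\Prb\Big(\sum_{U,u}w(U,u)>\delta M\Big)\leq r\exp\big(-\theta\delta M/r+o(M)\big).\]
As $\theta$ was arbitrary, the claim follows.
\end{proof}

Choose $\delta$ so small that $\delta f(\eta^D)\leq\varepsilon$ and that there are at most $e^{\varepsilon M}$ sets of at most $\delta M$ indices. By (T1), the nuclei with non-exceptional indices are pairwise disjoint. For these indices, the increasing events
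\[\{\text{some nucleus for }H_{k,j}\text{ meets }C_{k,j}\}\]
therefore occur disjointly, with witnesses $A\cap K_{k,j}$. By (T3) and Corollary~\ref{poisson}, each has probability at most $e^{-f(z_k)+o(1)}$, uniformly. Sum over the possible exceptional sets and apply BK, Claim~\ref{c4} and Lemma~\ref{var}. Since $b=o(h)$, we get
\begin{align*}
\Prb(\tau\text{ is open})
&\leq e^{-\omega(M)}+\exp\Big((2\varepsilon+o(1))M-(h-2b)\sum_kf(z_k)\Big)\\
&\leq\exp\Big(-\Big(d\int_\eta^{x-2\eta}f(t^D)\,dt-2\varepsilon-o(1)\Big)M\Big).
\end{align*}
Now sum over $\tau\in\mathcal T$, use Claim~\ref{c3}, and let $\varepsilon$ and $\eta$ tend to $0$.
\end{proof}

\section{The critical lengths}
Let $\mathcal G(n)$ be the event that every axis-parallel segment of $\ell$ sites in $[n]^d$ meets $A$. Since $p\ell\geq s^2$, this event holds whp whenever $\log n=O(s)$.

Suppose that $\mathcal G(n)$ holds and that a $D$-dimensional box $C\subseteq[n]^d$ rests on an infected face. If a segment of $\ell+1$ sites of $C$ is infected, then so is all of $C$ eventually. Indeed, the two-neighbour rule operates inside $C$. Under this rule an infected box containing the segment grows first in the directions transverse to the segment, and then along it.

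\subsection{The critical length of a layer}
\begin{lemma}\label{layer}
We have $W=(1+o(1))(\log2)^{1/D}M$. Also $I(n)=o(1)$ uniformly in $n\leq M^2$.
\end{lemma}

\begin{proof}
Let $n\leq b$. On the event defining $J(n)$, the box $[n]^D\times\{1\}$ lies in $\cl{A\cap[n]^d}_2$. Then $[b]^d$ contains a spot if $n\geq y$, and $A$ meets $[y]^d$ if $n<y$. So $I(n)\leq J(n)=o(1)$.

Let $b<n\leq M^2$. By Lemma~\ref{crude}(ii), whp $[n]^d$ contains no free droplet with diameter in $[b,2b]$. By~\eqref{sub}, this gives $I(n)=o(1)$. It also shows that, up to probability $o(1)$, the event defining $J(n)$ requires a nucleus meeting $[n]^D\times\{1\}$. By Corollary~\ref{poisson}, for fixed $t>0$,
\[\max_{n\leq tM}J(n)\leq1-e^{-t^D}+o(1).\]

Conversely, let $n=\lfloor tM\rfloor$. The cube $[n]^d$ contains $\lfloor n/m\rfloor^D$ disjoint cubes of side $m$ standing on $H_0$. With probability $1-e^{-t^D}+o(1)$, the translate of $\mathcal N$ occurs in one of them. On $\mathcal G(n)$ the first layer is then filled. Thus $J(\lfloor tM\rfloor)\to1-e^{-t^D}$, and this limit equals $1/2$ when $t^D=\log2$.
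\end{proof}

\subsection{Growth by layers}
Let $I_0(n)\leq I(n)$ be the probability that $A$ fills $[n]^d$ by layers.

\begin{lemma}\label{grow}
If $n\geq m$ and $\log n=O(s)$, then $I_0(n)\geq\exp\big(-(d\,\Phi(n/M)+o(1))M\big)$.
\end{lemma}

\begin{proof}
We require $\mathcal G(n)$ and $[m]^d\subseteq A$. For $m\leq j<n$, we pass from $[j]^d$ to $[j+1]^d$ by adding $d$ layers in turn, each on a face with sides at least $j$.

If $j+m\leq n$, stand $\lfloor j/m\rfloor^D$ disjoint cubes of side $m$ on the face, and require the corresponding copy of $\mathcal N$ in one of them. This has probability at least $1-\exp(-\rho(j-m+1)^D)$. The process in such a cube uses only the wall sites directly beneath it, so it produces an infected segment of $\ell+1$ sites in the new layer. If $j+m>n$, require instead that a fixed segment of $\ell+1$ sites of the new layer lies in $A$.

These events are increasing, and together they imply that $A$ fills $[n]^d$ by layers. By Harris's inequality,
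\[
I_0(n)\geq\Prb(\mathcal G(n))\,p^{m^d+dm(\ell+1)}\exp\Big(-d\sum_{i=1}^nf\big((i/M)^D\big)\Big).
\]
The prefactor is $e^{-o(M)}$, and the sum is at most $M\Phi(n/M)$.
\end{proof}

Beyond this range, growth costs almost nothing. The argument is that of~\cite{AL}.

\begin{lemma}\label{large}
There is a constant $C_1$ such that the following holds for small $p$ and all $j\geq G:=\lceil e^{C_1s}\rceil$. A $D$-dimensional box with sides at least $j$ and at most $\exp(j^{1/4})$ sites is spanned by $A$ with probability at least $1-\exp(-j^{1/3})$.
\end{lemma}

\begin{proof}
Growing from a corner shows that a $D$-dimensional cube of any side is spanned with probability at least
\[p\prod_{i\geq1}\big(1-e^{-qi^{D-1}}\big)^D\geq e^{-C_0s}\]
for some constant $C_0$. Take $C_1=10C_0$, so that $p\geq e^{-C_0s}\geq j^{-1/10}$.

Our box contains at least $j/2$ disjoint cubes of side $\lceil\sqrt j\rceil$. It is spanned if one of them is spanned and all its axis-parallel segments of $\lceil\sqrt j\rceil$ sites meet $A$. The probability of failure is at most $\exp(-j^{9/10}/2)+D\exp(j^{1/4}-j^{2/5})$.
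\end{proof}

A spanned $D$-dimensional box resting on an infected face becomes infected. Adding layers one at a time and using Lemmas~\ref{grow} and~\ref{large}, we obtain
\begin{equation}\label{all}
I_0(j)\geq\tfrac12I_0(G)\geq\exp\big(-(d\,\Phi(\infty)+o(1))M\big)\qquad\text{for all }j\geq G.
\end{equation}

\subsection{Completing the proofs}
\begin{proof}[Proof of Theorem~\ref{profile}]
Put $n=\lfloor xW\rfloor$ and $x'=x(\log2)^{1/D}$. By Lemma~\ref{layer}, $n/M\to x'$. Theorem~\ref{global}, Lemma~\ref{grow} and the continuity of $\Phi$ give
\[\log I(n)=-(d\,\Phi(x')+o(1))M .\]
Rescaling the variable of integration by $(\log2)^{1/D}$ gives the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{layer}, $\kappa_dW=(1+o(1))\Phi(\infty)M$. As $\varepsilon$ is arbitrary, we may replace $\kappa_dW$ by $\Phi(\infty)M$ in both parts.

(i) Lemma~\ref{layer} covers $n\leq M^2$, so let $n>M^2$. Choose $x$ with $\Phi(x)>(1-\varepsilon/2)\Phi(\infty)$, and put $a=\lceil dxM\rceil$. If $A$ fills $[n]^d$, then by~\eqref{sub} some cube of side $2a+1$ in $[n]^d$ contains a free droplet of diameter at least $a$. Applying Theorem~\ref{global} to each such cube, we find
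\[I(n)\leq n^d\exp\big(-(d\,\Phi(x)-o(1))M\big)=o(1).\]

(ii) Choose $\gamma>0$ with $(1-\gamma)(1+\varepsilon)>1$, and put $j=\lceil n^\gamma\rceil$. Then $j\geq G$ for small $p$, and $\lfloor n/j\rfloor^dI_0(j)\to\infty$ by~\eqref{all}. So whp one of $\lfloor n/j\rfloor^d$ disjoint cubes of side $j$ in $[n]^d$ is filled by layers.

By Lemma~\ref{large}, with probability at least $1-n^{2d}\exp(-j^{1/3})=1-o(1)$, every $D$-dimensional box in $[n]^d$ with sides at least $j$ is spanned by $A$. When both events hold, the filled cube grows layer by layer until it equals $[n]^d$.
\end{proof}

\end{document}
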